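\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem*{theorA}{Theorem~A}
\newtheorem*{theorB}{Theorem~B}
\newtheorem*{theorC}{Theorem~C}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{rem}[theor]{Remark}

\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\tr{\operatorname{tr}}
\def\bv{{\bf v}}
\def\br{{\bf r}}
\def\bc{{\bf c}}
\def\Grid{{\mathcal G}}
\def\eps{\varepsilon}

\title[Eigenvectors of random digraphs of constant degree]
{On delocalization and the mobility edge for random digraphs of constant average degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study eigenvectors of the $n\times n$ matrix $A$ with i.i.d.\ Bernoulli$(d/n)$ entries,
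where $d>1$ is a constant. We show that with probability tending to one
$$\|\bv\|_\infty\le \frac{\log^C n}{\sqrt n}$$
for {\it every} unit eigenvector $\bv$ whose eigenvalue satisfies $|\lambda|\ge 1+\kappa$.

Further, for $\kappa\le|\lambda|\le1-\kappa$ we find the exact exponent:
$$\|\bv\|_\infty=n^{-\max(1/2-\gamma,\,0)+o(1)},\qquad \gamma=\frac{\log|\lambda|}{\log d_*},$$
where $d_*<1$ is defined by $d_*e^{-d_*}=de^{-d}$.
The circle $|\lambda|=\sqrt{d_*}$ is a mobility edge. Inside it an eigenvector is carried by
polylogarithmically many coordinates, and outside it $n^{1-o(1)}$ coordinates are needed.

Earlier results on complete delocalization for this model require $d\to\infty$.
We also prove that the limiting spectral law of $A$ is supported on the whole disc of radius $\sqrt d$,
so that each of the regimes above contains a positive proportion of the eigenvalues.
\end{abstract}

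\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main definitions and earlier results}

Fix $d>1$, and let $A$ be the $n\times n$ matrix whose entries are independent, equal to $1$ with
probability $p=d/n$ and to $0$ otherwise. This is the adjacency matrix of the directed
Erd\H os--R\'enyi graph. If $A_{xy}=1$, we write $x\to y$ and call $y$ a {\it child} of $x$.
An eigenvector $\bv=(v_1,\dots,v_n)$ with eigenvalue $\lambda$ satisfies
\begin{equation}\label{eq: eig}
\lambda v_x=\sum_{y:\,x\to y}v_y,\qquad x\in[n].
\end{equation}
Let $v_1^*\ge\dots\ge v_n^*$ be the numbers $|v_x|$ in non-increasing order. A unit vector is
{\it completely delocalized} if $\|\bv\|_\infty\le n^{-1/2+o(1)}$. We put
$$q=e^{-d(1-q)}\in(0,1),\qquad d_*=dq<1.$$
Thus $q$ is the extinction probability of the Poisson$(d)$ Galton--Watson tree. Conditioned on
extinction, that tree is a Poisson$(d_*)$ tree.

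For dense matrices with independent entries, complete delocalization was proved by Rudelson and
Vershynin \cite{RV}. For the digraph it was proved by He \cite{He} when $d\ge n^{\eps}$.
Henheik and Knowles \cite{HK} obtained the optimal bound in the bulk for $d\ge C\log^2n$.
The work closest to ours is by Alt and Timhadjelt \cite{AT}. They reach $d$ of order $\log n$, and somewhat
smaller, for all eigenvalues away from zero. In the undirected graph, localized eigenvectors appear
at that same density \cite{ADK}.

When $d$ is constant, the known results mostly concern eigenvalues. Sah, Sahasrabudhe and Sawhney \cite{SSS}
proved that the empirical spectral distribution of $A$ converges to a deterministic law $\Sigma_d$.
The largest eigenvalue is $d+o(1)$, and all others have modulus at most $\sqrt d+o(1)$
\cite{BCN,Coste}. Eigenvectors of outliers are described in \cite{BCN}. Non-rigorous cavity
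computations for the spectrum, and for eigenvectors at its boundary, can be found in \cite{MNR,MN}.
For random {\it regular} digraphs of large constant degree, a weak form of delocalization was
obtained in \cite{LLTTY}. To our knowledge, the following problem has been open:
\begin{itemize}
\item For constant $d>1$, which eigenvectors of $A$ are delocalized, and is there a transition to localization?
\end{itemize}

\subsection{Existing methods: local laws, test projections, averaging}

A local law compares every diagonal entry of a resolvent with a deterministic number.
For constant $d$ these entries remain random in the limit, so no such comparison is available.

The geometric approach of \cite{RV,NV} deletes a few rows or columns of $A-z$ and considers a
{\it test projection} determined by the remaining ones. The deleted part is independent of that projection.
Lytova and Tikhomirov \cite{LT} combined this with an {\it averaging over tuples}. They estimate an event attached
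to one ordered $N$-tuple of coordinates, with $N$ polylogarithmic in $n$, and sum over all tuples.
The result is a statement about the whole profile of coordinates whose failure probability is exponentially
small in $N$. It therefore survives a union bound over $z$.

We take this scheme from \cite{LT}. There the estimate for one tuple comes from small ball inequalities for
dense rows. In our model a row vanishes with probability close to $e^{-d}$, and those inequalities fail.
We apply the averaging to a product of likelihood-type ratios instead. This gives a
self-consistent equation, valid down to the scale $\log^Cn/n$, which uses no concentration of individual rows.

\subsection{Main results}

We write {\it w.h.p.} for ``with probability tending to one as $n\to\infty$''.

\begin{theorA}
For any $d>1$ and $\kappa>0$ there is $C>0$ such that w.h.p.\ every unit eigenvector $\bv$ of $A$
with eigenvalue $|\lambda|\ge1+\kappa$ satisfies $\|\bv\|_\infty\le n^{-1/2}\log^Cn$.
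\end{theorA}

The theorem covers the spectral edge, and $d$ may be arbitrarily close to one.
Inside the unit disc complete delocalization fails. For $0<|\lambda|<1$ set
$$\gamma=\gamma(\lambda):=\frac{\log|\lambda|}{\log d_*}.$$

\begin{theorB}
For any $d>1$ and $\kappa,\eps>0$ there is $C>0$ such that w.h.p.\ every unit eigenvector $\bv$ of $A$
with eigenvalue $\kappa\le|\lambda|\le1-\kappa$ satisfies
\begin{equation}\label{eq: B1}
n^{-\max(1/2-\gamma,\,0)}\log^{-C}n\le\|\bv\|_\infty\le n^{-\max(1/2-\gamma,\,0)+\eps}
\end{equation}
and
\begin{equation}\label{eq: B2}
v_j^*\le\Big(\frac{\log^Cn}{j}\Big)^{\gamma}\|\bv\|_\infty,\qquad j\in[n].
\end{equation}
\end{theorB}

Note that $\gamma=1/2$ exactly when $|\lambda|=\sqrt{d_*}$. Summing the squares in \eqref{eq: B2},
and using \eqref{eq: B1} and Theorem~A, we obtain the mobility edge.

\begin{cor*}
For any $d>1$ and $\kappa,\eps>0$ there are $C,c>0$ such that w.h.p.\ every unit eigenvector satisfies
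\begin{align*}
&\sum_{j>\log^Cn}(v_j^*)^2\le\frac1{\log n}&&\mbox{if }\ \kappa\le|\lambda|\le\sqrt{d_*}-\kappa,\\
&\sum_{j\le n^{1-\eps}}(v_j^*)^2\le n^{-c}&&\mbox{if }\ |\lambda|\ge\sqrt{d_*}+\kappa\ \mbox{ and }\ \big||\lambda|-1\big|\ge\kappa.
\end{align*}
\end{cor*}

Our last result shows that none of these regimes is empty. It confirms the boundary of the
spectrum predicted by the cavity method \cite{MNR}.

\begin{theorC}
For any $d>1$ the support of $\Sigma_d$ is the disc $\{|z|\le\sqrt d\}$. In particular, for any
$0<r_1<r_2<\sqrt d$ there is $c>0$ such that w.h.p.\ at least $cn$ eigenvalues satisfy $r_1<|\lambda|<r_2$.
\end{theorC}

\begin{rem}
The origin and the unit circle have to be excluded. A zero column of $A$ gives a null vector with one
non-zero coordinate. With probability bounded away from zero, some column has its only $1$ on the diagonal,
and this gives such an eigenvector with $\lambda=1$. We do not treat eigenvalues approaching these sets,
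and we do not optimize the powers of $\log n$. By transposition, all results hold for left eigenvectors.
\end{rem}

\subsection{Overview of the proof of Theorems A, B and C}

We use the regularized projection $P=\eta^2((A-z)^*(A-z)+\eta^2)^{-1}$.
Its diagonal dominates the squared coordinates of eigenvectors with eigenvalue near $z$.

The main step is the bound $\tr P\le Cn\eta$ for $\eta\ge\log^Cn/n$ and $|z|^2>d_*$
(Section~\ref{s: wegner}). Averaging over tuples shows that the empirical law of the numbers $P_{xx}/\eta$
almost solves the cavity equation. At $\eta=0$ this equation has a one-parameter scaling symmetry and a trivial solution,
and its solutions could a priori escape to infinity. In Section~\ref{s: cavity} we rule out the escape by a
conservation law and show that the trivial solution is unstable. A trace identity fixes the scaling.
We then decrease $\eta$ in dyadic steps, as is customary for local laws \cite{ESY}.

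Once $\tr P$ is small, test projections show that very few edges leaving an explored set of vertices
end at a large coordinate. So \eqref{eq: eig} essentially acts along a single path, and each step to a
child multiplies the value by $\lambda$. For $|\lambda|>1$ this gives a maximum principle (Section~\ref{s: flat}).
For $|\lambda|<1$ the values grow against the direction of the edges. Large values can then occur only on
paths with few ancestors, and such paths have length at most about $\log n/\log(1/d_*)$
(Section~\ref{s: inside}). Theorem~C follows from a strict convexity property of the cavity equation
(Section~\ref{s: support}).

\section{Preliminaries}\label{s: prelim}

Constants $C,c>0$ may depend on $d$ and on the fixed parameters of the statement, and $n$ is always large.
We write $\|\cdot\|_1$ for the trace norm and $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm.
A {\it path} is a directed path with distinct vertices, and its length is its number of edges.

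For $z\in{\mathbb C}$ and $\eta\in(0,1]$ put $B=A-z$ and
$$P=\eta^2(B^*B+\eta^2)^{-1},\qquad Q=\eta^2(BB^*+\eta^2)^{-1},\qquad \Gamma=(B^*B+\eta^2)^{-1}B^*.$$
Since $\tr P=\tr Q$, we may define
$$a_x=P_{xx}/\eta,\qquad b_x=Q_{xx}/\eta,\qquad m=\frac1n\sum_xa_x=\frac1n\sum_xb_x.$$
Halving $\eta$ changes $a_x$ and $b_x$ by a factor in $[1/2,2]$. Transposing $A$ interchanges $a$ and $b$.

For $S\subset[n]$ let $A_S$ be the principal submatrix. The objects $P_S,Q_S,\Gamma_S,a^S,b^S$ are
computed from $A_S$ and extended by zeros. For $R\subset[n]$, the test projection $P^{[R]}$ is defined like $P$,
with the rows of $B$ indexed by $R$ replaced by zeros. We abbreviate $P^{[x]}=P^{[\{x\}]}$.

\begin{lemma}\label{l: det}
Let $x\in[n]$, and let $\br$ and $\bc$ be the $x$-th row and column of $A$.
\begin{itemize}
\item[(i)] $P_{xx}=\max\{|u_x|^2:\ \|u\|_2^2+\eta^{-2}\|Bu\|_2^2\le1\}$. Moreover, $P\preceq P^{[R]}$ and
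$\|P^{[R]}-P\|_1\le|R|$.
\item[(ii)] $\|P-P_S\|_1\le2(n-|S|)$, and the same holds for $Q$.
\item[(iii)] Let $S=[n]\setminus\{x\}$ and
$$X=\eta+\eta^{-1}\br P_S\br^T,\qquad Y=\eta+\eta^{-1}\bc^TQ_S\bc,\qquad \zeta=A_{xx}-z-\br\Gamma_S\bc.$$
Then $(a_x,b_x,\Gamma_{xx})=(X,Y,\bar\zeta)/(XY+|\zeta|^2)$.
\item[(iv)] $|z|^2a_x\le\eta+\eta^{-1}\br P^{[x]}\br^T$.
\end{itemize}
\end{lemma}
\begin{proof}
The constraint in (i) reads $u^*P^{-1}u\le1$, which gives the formula. Deleting rows decreases $B^*B$
by a matrix of rank at most $|R|$, and $0\preceq P,P^{[R]}\preceq I$. This gives the rest of (i). Next,
$$\begin{pmatrix}-i\eta&B\\B^*&-i\eta\end{pmatrix}^{-1}
=\begin{pmatrix}iQ/\eta&\Gamma^*\\ \Gamma&iP/\eta\end{pmatrix}.$$
Passing to $A_S$ deletes $2(n-|S|)$ indices from the matrix on the left. Hence $P-P_S$ has rank at most $2(n-|S|)$
and norm at most one, which gives (ii). The Schur complement on the two copies of $x$ is
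$\left(\begin{smallmatrix}-iX&\zeta\\ \bar\zeta&-iY\end{smallmatrix}\right)$, which gives (iii).
For (iv), write $zu_x=\br u-(Bu)_x$. Apply the Cauchy--Schwarz inequality, using
$u^*(P^{[x]})^{-1}u+\eta^{-2}|(Bu)_x|^2=u^*P^{-1}u\le1$.
\end{proof}

We let $(z,\eta)$ range over the grid
$$\Grid=\big\{(z,\eta):\ z\in n^{-1}(\Z+i\Z),\ |z|\le d+2,\ \eta\in\{1,\tfrac12,\tfrac14,\dots\},\ \eta\ge1/n\big\},$$
which has at most $n^3$ elements. If $A\bv=\lambda\bv$, $\|\bv\|_2=1$ and $|z-\lambda|\le\eta$, then by
Lemma~\ref{l: det}(i)
\begin{equation}\label{eq: vP}
|v_x|^2\le2P_{xx},\qquad x\in[n].
\end{equation}

\begin{theor}[\cite{Coste}]\label{th: coste}
For any $d>1$ and $\eps>0$, w.h.p.\ the largest eigenvalue of $A$ lies within $\eps$ of $d$,
and all other eigenvalues have modulus at most $\sqrt d+\eps$.
\end{theor}

\begin{lemma}\label{l: graph}
Let $\ell_0=O(\log\log n)$. W.h.p.\ the graph has at most $2dn$ edges, all degrees are at most $\log n$, at most
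$\log^Cn$ vertices lie within directed distance $\ell_0$ of any given vertex, and $(A^k)_{xy}\le2$ for all $k\le\ell_0$
and all $x,y$.
\end{lemma}
\begin{proof}
The first two claims follow from Chernoff's inequality. By the same inequality, a given set of at most $t$ fresh rows,
$t\ge\log n$, contains at most $8dt$ ones with probability at least $1-n^{-5}$. So spheres of radius $j$ have size at most
$(8d)^j\log n$. While we explore a ball of polylogarithmic size, two or more edges end at already discovered vertices
with probability at most $n^{-2}\log^Cn$. Hence w.h.p.\ each ball contains at most one cycle, directions ignored.
In such a graph at most two directed walks of a given length join two given vertices.
\end{proof}

The next lemma is the form in which we use test projections.

\begin{lemma}\label{l: hits}
Fix $(z,\eta)$. Reveal entries of $A$ one at a time, every decision depending only on the values already seen.
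Then choose a set $R$ with $|R|\le K$ as a function of those values.
Let $\Lambda$ consist of the $k$ indices $y$ with the largest $P^{[R]}_{yy}$, ties being broken in a fixed way. Then
$$P_{yy}\le(\tr P+K)/k\quad\mbox{for all }y\notin\Lambda.$$
Given the revealed values, the probability that at least $s$ unrevealed edges go from $R$ into $\Lambda$
is at most $(Kkp)^s/s!$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{l: det}(i). For the second, condition also on the rows outside $R$.
This fixes $\Lambda$, and the unrevealed entries in $R\times\Lambda$ remain independent Bernoulli$(p)$ variables.
\end{proof}

\section{A maximum principle outside the unit disc}\label{s: flat}

Here we show that for $|z|>1$ no diagonal entry of $P$ is much larger than the average one.
The size of the average is estimated later.

\begin{prop}\label{p: flat}
For any $\kappa>0$ there is $C>0$ such that, with $K=\log^Cn$, w.h.p.
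$$\max_xP_{xx},\ \max_xQ_{xx}\le K\Big(\frac{1+\tr P}{n}+\eta^2\Big)$$
for all $(z,\eta)\in\Grid$ with $|z|\ge1+\kappa$.
\end{prop}
\begin{proof}
By transposition it is enough to treat $P$. Take $\ell_0=\lceil3\log\log n/\log(1+\kappa)\rceil$, and let $K_1$ be the
bound on the size of balls from Lemma~\ref{l: graph}.

Fix $x$ and $0\le j<\ell_0$. Reveal the rows of the vertices at distance less than $j$ from $x$, and let $R$ be the ball of
radius $j$. Every vertex at distance $j+1$ is the end of an unrevealed edge from $R$. When $|R|\le K_1$, apply
Lemma~\ref{l: hits} with $k=\lfloor n/(dK_1)\rfloor$ and $s=\lceil\log n\rceil$. The failure probability $1/s!$ is smaller than
any power of $n$. So w.h.p., for all $x$ and all $(z,\eta)\in\Grid$, the ball of radius $\ell_0$ around $x$ contains
at most $1+\ell_0\log n$ vertices $y$ with
$$P_{yy}>\theta:=2dK_1(\tr P+K_1)/n.$$

Let $M=\max_y\sqrt{P_{yy}}$, and let $\|u\|_2^2+\eta^{-2}\|Bu\|_2^2\le1$. Then $|u_y|\le\sqrt{P_{yy}}$ for all $y$,
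and $\|Bu\|_2\le\eta$. We use the identity
$$z^{\ell_0}u=A^{\ell_0}u-\sum_{k<\ell_0}z^{\ell_0-1-k}A^kBu.$$
Together with Lemma~\ref{l: graph} it gives
$$|u_x|\le\frac{2(1+\ell_0\log n)}{\log^3n}M+2K_1\sqrt\theta+2\ell_0K_1\eta.$$
The supremum of the left side over $u$ and $x$ is $M$, and the coefficient of $M$ on the right is less than $1/2$.
The result follows.
\end{proof}

\section{A priori estimates for the cavity equation}\label{s: cavity}

This section does not involve the matrix. Let $\varrho>0$ and $\eta\in[0,1]$, and let $\mu,\nu$ be probability measures on
$[0,\infty)$. Take independent variables $\alpha,\alpha_k\sim\mu$ and $\beta,\beta_k\sim\nu$, and independent
Poisson$(d)$ variables $D,D'$. Put
\begin{equation}\label{eq: cav}
X=\eta+\sum_{k\le D}\alpha_k,\quad Y=\eta+\sum_{k\le D'}\beta_k,\quad
\hat\alpha=\frac{X}{\varrho+XY},\quad\hat\beta=\frac{Y}{\varrho+XY}.
\end{equation}
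We call $(\mu,\nu)$ a {\it solution} if $\hat\alpha\sim\mu$ and $\hat\beta\sim\nu$.
Equations of this type appear in \cite{RP,BCC}. A solution is {\it non-trivial} if neither measure is $\delta_0$.
In that case $\Prob\{\alpha>0\}$ equals $1$ for $\eta>0$. For $\eta=0$ it is the positive root of $x=1-e^{-dx}$, that is, $1-q$.
The same holds for $\beta$. For $\eta>0$ we also have $\alpha,\beta\le1/\eta$.

For a solution, the size-biasing identity for the Poisson law gives
\begin{equation}\label{eq: mecke}
d\,\Exp G(\alpha,\beta)=\Exp\sum_{k\le D}G\Big(\alpha_k,\frac{Y}{\varrho+(X-\alpha_k)Y}\Big)
=\Exp\sum_{k\le D'}G\Big(\frac{X}{\varrho+X(Y-\beta_k)},\beta_k\Big)
\end{equation}
for every integrable $G$. In the first sum the expression $\beta/(1+\alpha\beta)$ becomes $\hat\beta$.
In the second sum $\alpha/(1+\alpha\beta)$ becomes $\hat\alpha$.

The first lemma says that $\alpha$ and $\beta$ cannot both be large. It comes from the conservation of the
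flow that puts weight $\alpha\beta/(1+\alpha\beta)$ on an edge.

\begin{lemma}\label{l: flow}
Let $0<\varrho_0\le\varrho\le\varrho_1$. There is $C=C(d,\varrho_0,\varrho_1)$ such that every solution with finite means satisfies
$$\Prob\{\alpha\ge t\}^2\,\Prob\{\beta\ge t'\}\le\frac{C}{\log(tt')}\qquad\mbox{for all $t,t'>0$ with }tt'\ge C.$$
The same holds with $\alpha$ and $\beta$ interchanged.
\end{lemma}
\begin{proof}
We may assume that $\eta t'\le1$, since otherwise the left side vanishes. Let $f(u)=\max(\log(t'u),0)$ and
$$\pi_k=\alpha_k\hat\beta,\qquad\tilde\alpha_k=\alpha_k\frac{\varrho+(X-\alpha_k)Y}{\varrho+XY}.$$
Apply \eqref{eq: mecke} to $G=\frac{\alpha\beta}{1+\alpha\beta}f\big(\frac{\alpha}{1+\alpha\beta}\big)$. This gives
$\Exp\sum_k\pi_kf(\tilde\alpha_k)=\Exp[(Y-\eta)\hat\alpha f(\hat\alpha)]$.
Since $\sum_k\pi_k=(X-\eta)\hat\beta$ and $X\hat\beta=Y\hat\alpha$, we get
\begin{equation}\label{eq: flow}
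\Exp\sum_{k\le D}\pi_k\big(f(\tilde\alpha_k)-f(\hat\alpha)\big)=\eta\,\Exp\big[(\hat\beta-\hat\alpha)f(\hat\alpha)\big]
\le\eta t'\,\Exp[\hat\alpha\hat\beta]\le\frac1{4\varrho}.
\end{equation}
If $\pi_k>0$, then $\pi_k\le\alpha_k/X$ and
$f(\hat\alpha)-f(\tilde\alpha_k)\le\hat\alpha/\tilde\alpha_k\le X/(\varrho\alpha_k)$.
So every term on the left of \eqref{eq: flow} is at least $-1/\varrho$. It follows that the sum of the
positive parts of these terms has expectation at most $(d+1)/\varrho$.

Suppose $tt'\ge\max(\varrho_1,4)$, and consider the event
$$D=2,\quad \alpha_1,\alpha_2\ge t,\quad D'=1,\quad\beta_1\ge t'.$$
On it $\hat\alpha\le1/Y\le1/t'$, so $f(\hat\alpha)=0$. Say $\alpha_1\ge\alpha_2$. As $\eta\le1/t'\le t$, we have
$X\le3\alpha_1$. Also $\varrho\le\alpha_1Y$. Hence $\pi_1\ge1/4$ and $\tilde\alpha_1\ge\pi_1\alpha_2\ge t/4$.
The first term is therefore at least $\frac14\log(tt'/4)$. The event has probability
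$\frac12d^3e^{-2d}\,\Prob\{\alpha\ge t\}^2\,\Prob\{\beta\ge t'\}$, and the result follows.
\end{proof}

The second lemma gives lower bounds. Its first part expresses the instability of the trivial solution for $\varrho<d$.

\begin{lemma}\label{l: scales}
Let $0<\varrho_0\le\varrho\le\varrho_1<d$. There are $\theta,c>0$, depending only on $d,\varrho_0,\varrho_1$, with the following property.
For every non-trivial solution with finite means there are $s_a,s_b>0$ such that
$$\Exp\min(\alpha/s_a,1)=\Exp\min(\beta/s_b,1)=\theta,$$
and any such numbers satisfy:
\begin{itemize}
\item[(i)] $s_as_b\ge c$;
\item[(ii)] for every $\delta>0$ there is $\eps=\eps(\delta,d,\varrho_0,\varrho_1)>0$ such that
$\Prob\{X\le\eps s_a\}\le q+\delta$ and $\Prob\{Y\le\eps s_b\}\le q+\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\bar\varrho=\max(\varrho_1,1)<d$. Choose $\theta<\min(1-q,e^{-d})$ and $\delta_0>0$ so small that
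\begin{equation}\label{eq: theta}
(e^{-d\theta}-\delta_0)(1-e^{-d\theta})>\theta(\bar\varrho+\delta_0).
\end{equation}
The numbers $s_a,s_b$ exist by continuity, since $\alpha$ and $\beta$ are positive with probability at least $1-q$.

(i) If $D=0$, then $\hat\beta\ge\eta/(\varrho+1)$. This event has probability $e^{-d}>\theta$, so $s_b\ge\eta/(\varrho+1)$.
With probability at least $e^{-d\theta}$, no $\beta_k$ with $k\le D'$ exceeds $s_b$, and then $Y\le(\varrho+1+D')s_b$.
If $s_as_b$ is smaller than a suitable constant, Markov's inequality therefore gives
$\Prob\{s_aY\le\delta_0\}\ge e^{-d\theta}-\delta_0$. On this event
$$\min(\hat\alpha/s_a,1)\ge\frac{\min(X/s_a,1)}{\bar\varrho+\delta_0}.$$
Further,
$$\Exp\min(X/s_a,1)\ge1-\Exp\prod_{k\le D}\big(1-\min(\alpha_k/s_a,1)\big)=1-e^{-d\theta}.$$
Since $X$ and $Y$ are independent, we obtain a contradiction with \eqref{eq: theta}.

(ii) Let $w(t)=\Prob\{\alpha\ge t\}$. Then $w(\theta s_a/2)\ge\theta/2$, so Lemma~\ref{l: flow} gives
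\begin{equation}\label{eq: tight}
\Prob\{s_a\beta\ge M\}\le C/\log M\qquad\mbox{for }M\ge C.
\end{equation}
Also $\eta s_a\le\eta\,\Exp\alpha/\theta\le1/\theta$. Hence for any $\delta_1>0$ there is $\eps_1\in(0,\theta/2]$,
independent of the solution, such that $\Prob\{Y\le1/(2t)\}\ge1-\delta_1$ for all $t\le\eps_1s_a$.
We have $\hat\alpha\ge t$ whenever $X\ge2\bar\varrho t$ and $Y\le1/(2t)$. Therefore
$$w(t)\ge(1-\delta_1)\big(1-e^{-d\,w(2\bar\varrho t)}\big),\qquad t\le\eps_1s_a.$$
The iterates of the increasing map $x\mapsto(1-\delta_1)(1-e^{-dx})$, started at $\theta/2$, converge to its positive
fixed point. That point tends to $1-q$ as $\delta_1\to0$. So for any $\delta_2>0$, a bounded number of iterations yields
$w(2\eps s_a)\ge1-q-\delta_2$ for some constant $\eps>0$. Then
$\Prob\{X\le\eps s_a\}\le e^{-d(1-q-\delta_2)}=qe^{d\delta_2}$. The argument for $Y$ is the same.
\end{proof}

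\section{Averaging over tuples and small singular values. Proof of Theorem A}\label{s: wegner}

We now connect the matrix with the cavity equation. Set $N=\lceil\log^2n\rceil$, and call $S\subset[n]$ {\it admissible} if
$|S|\ge n-N$. The following lemma is our version of the averaging argument of \cite{LT}.
It needs no upper bound on the test function.

\begin{lemma}\label{l: aver}
For $x\in S\subset[n]$ let $\phi(S,x)\ge1$ be a function of $A_S$. Put
$$F(S)=\frac1{|S|}\sum_{x\in S}\phi(S,x),\qquad \psi(S,x)=\Exp\big[\phi(S\cup\{x\},x)\,\big|\,A_S\big]\quad(x\notin S).$$
Then for any $\delta>0$, with probability at least $1-(1+\delta)^{-N}$,
\begin{equation}\label{eq: aver}
\min_SF(S)\le(1+\delta)\max_{S,\ x\notin S}\psi(S,x),
\end{equation}
where $S$ runs over the admissible sets.
\end{lemma}
\begin{proof}
For an ordered tuple $(x_1,\dots,x_N)$ of distinct indices let $S_j=[n]\setminus\{x_1,\dots,x_j\}$, and consider
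$$\prod_{j=1}^N\frac{\phi(S_{j-1},x_j)}{\psi(S_j,x_j)}.$$
Given $A_{S_j}$, the $j$-th factor has mean one and all later factors are fixed. So the product has expectation one.
Let $Z$ be its average over all tuples; then $\Exp Z=1$. Bound each denominator by $\max\psi$, and average successively over
$x_N,\dots,x_1$. This gives the deterministic inequality $Z\ge(\min F/\max\psi)^N$. Markov's inequality finishes the proof.
\end{proof}

Let $K$ be given by Proposition~\ref{p: flat} with $1+\kappa=d^{3/8}$. Put $T=K\sqrt{\log n}$, and let $\eta_*$ be the smallest
power of $2$ exceeding $K\log^3n/n$. Thus
\begin{equation}\label{eq: small}
TN/(n\eta)=o(1)\qquad\mbox{uniformly for }\eta\ge\eta_*.
\end{equation}

\begin{prop}\label{p: wegner}
For any $\varrho_0\in(d_*,1)$ there is $L_0>0$ such that w.h.p.\ $\tr P\le L_0n\eta$ for all $(z,\eta)\in\Grid$ with
$|z|^2\ge\varrho_0$ and $\eta\ge\eta_*$.
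\end{prop}
\begin{proof}
Let $\Omega_n$ be the event on which the graph has at most $2dn$ edges, the conclusion of Proposition~\ref{p: flat} holds with
the above $K$, and \eqref{eq: aver} holds with $\delta=\log^{-1/2}n$ for all $(z,\eta)\in\Grid$ and all test functions
$\phi(S,x)=f(a^S_x)$ and $\phi(S,x)=f(b^S_x)$, where $f(t)$ is one of
$$1+e^{-jt},\quad 2-e^{-jt}\quad(j\in[n]),\qquad 1+t,\qquad 1+\min(t,T)^2.$$
Since $(1+\delta)^{-N}$ is smaller than any power of $n$, we have $\Prob(\Omega_n)\to1$. Put
$$\omega=\min\Big(\frac1n\sum_x\min(a_x,1),\ \frac1n\sum_x\min(b_x,1)\Big).$$
Call $(z,\eta)$ {\it $L$-good} if $m\le L$ and, in the case $|z|^2<d^{3/4}$, also $\omega\ge1/L$.

For $\eta=1$ we have $m\le1$, and Jensen's inequality gives $\omega=m\ge(1+\|B\|_{HS}^2/n)^{-1}\ge c$ on $\Omega_n$.
If $(z,2\eta)$ is $L$-good, then $(z,\eta)$ is $2L$-good. So it suffices to find a large $L_0$ with the following property:
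for large $n$, on $\Omega_n$, every $2L_0$-good pair with $|z|^2\ge\varrho_0$ and $\eta\ge\eta_*$ is $L_0$-good.

Suppose that some $L_0$ lacks this property. Then there is a sequence of values of $n$, of matrices in $\Omega_n$, and of pairs
$(z,\eta)$ that are $2L_0$-good but not $L_0$-good. Passing to a subsequence, we may assume that $|z|^2\to\varrho$,
$\eta\to\eta_\infty$ and $m\to m_\infty\le2L_0$, and that the empirical laws of $(a_x)$ and $(b_x)$ converge weakly to $\mu$ and
$\nu$. These measures have means at most $m_\infty$. We may also assume that $|z|^2<d^{3/4}$ either for all $n$ or for none.
We will bound $m_\infty$, and $1/\lim\omega$ where needed, by a constant that does not depend on $L_0$.
This is a contradiction once $L_0$ is large.

\smallskip
\underline{Step 1}: {\it $(\mu,\nu)$ is a solution with parameters $(\varrho,\eta_\infty)$.}
All statements about $S$ below are uniform over admissible sets. By Lemma~\ref{l: det}(ii) and \eqref{eq: small},
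$$\frac1n\sum_y|a^S_y-a_y|\le\frac{2N}{n\eta}=o(1),$$
and the same holds for $b$. So the empirical laws of $a^S$ and $b^S$ converge to $\mu$ and $\nu$, and $\tr P_S=O(n\eta)$.

Condition on $A_S$, add an independent row $\br$ and column $\bc$ with index $x\notin S$, and apply Lemma~\ref{l: det}(iii) to
$A_{S\cup\{x\}}$. We have $\|P_S\|_{HS}^2\le\tr P_S$ and $\|\Gamma_S\|_{HS}^2\le\eta^{-2}\tr P_S$. Hence
$$\Exp\Big|X-\eta-\sum_y\br_ya^S_y\Big|,\quad \Exp|\br\Gamma_S\bc|\ \le\ \frac{p^2n}{\eta}(\tr P_S)^{1/2}=O\big((n\eta)^{-1/2}\big),$$
and similarly for $Y$. The sums $\sum_y\br_ya^S_y$ and $\sum_y\bc_yb^S_y$ are independent and converge in law to compound Poisson
variables. So $|\zeta|^2\to\varrho$ in probability, and $(X,Y)$ converges in law to the pair in \eqref{eq: cav}.
For $f=1+e^{-jt}$ and $f=2-e^{-jt}$, inequality \eqref{eq: aver} gives $\Exp f(\alpha)\le\Exp f(\hat\alpha)$ in the limit.
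Thus $\Exp e^{-j\alpha}=\Exp e^{-j\hat\alpha}$ for all $j$, and $\hat\alpha\sim\mu$. In the same way $\hat\beta\sim\nu$.

\smallskip
\underline{Step 2}: {\it the case $|z|^2<d^{3/4}$.}
Let $P^{[x]}$ be computed from $A_{S\cup\{x\}}$ and extended by zeros, and let $a^{[x]}_y=P^{[x]}_{yy}/\eta$.
For every value of the added column, Lemma~\ref{l: det}(i) and (ii) give
\begin{equation}\label{eq: compare}
\sum_y|a^{[x]}_y-a_y|\le(2N+3)/\eta.
\end{equation}
By Lemma~\ref{l: det}(iii) and (iv), for any $M>0$,
$$a_x^{S\cup\{x\}}\le M+{\bf 1}_{\{Y<1/M\}}\,|z|^{-2}\big(\eta+\eta^{-1}\br P^{[x]}\br^T\big).$$
Neither $Y$ nor $P^{[x]}$ depends on $\br$. The expectation of $\eta^{-1}\br P^{[x]}\br^T$ over $\br$ is at most
$\eta^{-1}(p\tr P^{[x]}+p^2n)=dm+o(1)$. So \eqref{eq: aver} with $f=1+t$ yields, in the limit,
\begin{equation}\label{eq: mean}
m_\infty\le M+\Prob\{Y\le1/M\}\,\frac{1+dm_\infty}{\varrho}.
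\end{equation}
By transposition the same holds with $X$ in place of $Y$.

The solution is non-trivial because $\omega\ge1/(2L_0)$. Apply Lemma~\ref{l: scales} with $\varrho_1=d^{3/4}$.
Choose $\delta$ in part (ii) so that $d(q+\delta)<\varrho_0$; this is where we use $\varrho_0>d_*$. Taking $M=1/(\eps s_b)$ in
\eqref{eq: mean}, we get $m_\infty\le C(1+1/s_b)$. Similarly $m_\infty\le C(1+1/s_a)$.
Since $s_as_b\ge c$, it follows that $m_\infty\le C$. Then $s_a,s_b\le m_\infty/\theta\le C$, and so $s_a,s_b\ge c$.
Hence $\lim\omega\ge\theta\min(s_a,s_b,1)\ge c$. None of these constants depends on $L_0$.

\smallskip
\underline{Step 3}: {\it the case $|z|^2\ge d^{3/4}$.}
Proposition~\ref{p: flat} gives $\max_ya_y\le K(m+2)\le T/2$. Put $m_2=n^{-1}\sum_ya_y^2$. For $f=1+\min(t,T)^2$, which is
$2T$-Lipschitz, we have $F(S)\ge1+m_2-o(1)$ by \eqref{eq: small}.

To bound $\psi$, let $t_y=\min(a^{[x]}_y,T)^{1/2}$ and $M_j=n^{-1}\sum_yt_y^j$. By \eqref{eq: compare} we have
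$M_4\le m_2+o(1)$ and $M_2\le m+o(1)$, and at most $CN/(\eta T)$ indices satisfy $a^{[x]}_y>T$.
The event that $\br_y=1$ for one of these indices contributes $O(TN/(n\eta))=o(1)$ to $\psi$.
Outside this event, Lemma~\ref{l: det}(iv) gives
$$|z|\,\big(a_x^{S\cup\{x\}}\big)^{1/2}\le1+\sum_y\br_yt_y.$$
Expand the fourth power, and use $M_1^2\le M_2$ and $M_3^2\le M_2M_4$. We obtain
$$\Exp\Big(1+\sum_y\br_yt_y\Big)^4\le dM_4+C(1+M_2)M_4^{1/2}+C(1+M_2)^2.$$
Since $d/|z|^4\le d^{-1/2}<1$, inequality \eqref{eq: aver} implies $m_2\le C(1+m)^2$, with $C$ depending only on $d$.
The same bound holds for $b$. If $m_\infty>1$, the Paley--Zygmund inequality shows that $\Prob\{\alpha\ge m_\infty/3\}$ and
$\Prob\{\beta\ge m_\infty/3\}$ are at least $c(d)$. Lemma~\ref{l: flow} then gives $m_\infty\le C$. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem~\ref{th: coste} we may assume that $|\lambda|\le d+1$. Take the grid point $z$ nearest to $\lambda$, and
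$\eta=\eta_*$. Proposition~\ref{p: wegner} gives $\tr P\le\log^Cn$. Now apply \eqref{eq: vP} and Proposition~\ref{p: flat}
with $\kappa/2$ in place of $\kappa$.
\end{proof}

We will also need a bound on multiplicities that holds in the whole punctured plane.

\begin{cor}\label{c: mult}
W.h.p.\ every non-zero eigenvalue of $A$ has geometric multiplicity at most $K_0=\log^Cn$.
\end{cor}
\begin{proof}
Let $|\lambda|\ge1$, and take $z$ and $\eta$ as in the last proof. On the eigenspace we have $\|Bu\|_2\le\eta\|u\|_2$.
So its dimension is at most the number of singular values of $B$ in $[0,\eta]$, which is at most $2\tr P\le\log^Cn$.
Any non-zero eigenvalue is an algebraic integer, so it has a Galois conjugate of modulus at least one.
Conjugation does not change the rank of $A-\lambda$.
\end{proof}

\section{Eigenvectors inside the unit disc. Proof of Theorem B}\label{s: inside}

Throughout this section $\kappa\le|\lambda|\le1-\kappa$. We prove the upper bound in \eqref{eq: B1} first.
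Then we prove \eqref{eq: B2}, which implies the lower bound.

\subsection{Paths of large coordinates}

\begin{prop}\label{p: upper}
For any $\eps\in(0,1/2)$, w.h.p.\ every unit eigenvector with $|\lambda|\le1-\kappa$ and $\gamma(\lambda)\le1/2-\eps$ satisfies
$\|\bv\|_\infty\le n^{-1/2+\gamma+2\eps}$.
\end{prop}
\begin{proof}
Put
$$\ell=\Big\lceil\frac{(1+\eps)\log n}{\log(1/d_*)}\Big\rceil,\qquad H=\lceil\log^2n\rceil,\qquad w=\lceil\log n\rceil.$$

\underline{Step 1}: {\it an exploration attached to a path.}
Fix distinct vertices $x_0,\dots,x_k$ with $k\le\ell$. Reveal the entries $A_{x_ix_{i+1}}$, and continue only if they all equal
one. Declare $x_0,\dots,x_k$ {\it discovered}. For $i=0,\dots,k$ in turn, run the following search.

Generation $0$ is $\{x_i\}$. Given generation $j<H$, reveal one by one the entries $A_{uy}$ with $y$ in that generation and $u$
not yet discovered. When $A_{uy}=1$, the vertex $u$ becomes discovered and joins generation $j+1$. Stop revealing for this
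generation as soon as it has $w$ elements. Call $x_i$ {\it open} if generation $H$ is non-empty.

Let $R$ be the set of all discovered vertices, so that $|R|\le\log^5n$. Each vertex of $R$ has at most one revealed outgoing edge.
Entries between $x_0,\dots,x_k$, other than the edges of the path, stay unrevealed. Each open vertex is the end of a
revealed path of length $H$, which we call its {\it ray}. Different rays are disjoint.

Given the earlier searches, $x_i$ fails to be open with probability at most $q+o(1)$. Indeed, until a generation of size $w$
appears, the search is within total variation $o(1)$ of a Poisson$(d)$ branching process.
Since $d>1$, a generation of size $w$ is followed by another one except with probability $e^{-cw}$, and $He^{-cw}=o(1)$.

\smallskip
\underline{Step 2}: {\it three properties of the graph.}
Apply Lemma~\ref{l: hits} to this exploration, with $\eta=\eta_*$ and $|\Lambda|=\lceil n^{1-\eps}\rceil$.
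The expected number of paths of length at most $\ell$ is at most $(\ell+1)nd^\ell\le n^C$. So for a sufficiently large constant
$s$, w.h.p.
\begin{itemize}
\item[(a)] for every path of length at most $\ell$ and every grid point $z$, at most $s$ unrevealed edges go from $R$ into $\Lambda$.
\end{itemize}
Call a path {\it thin} if at most $s$ of its vertices are open. The expected number of thin paths of length $k\le\ell$ is at most
$$nd^k(k+2)^s(q+o(1))^{k+1-s}\le n\,(d_*+o(1))^k\log^Cn.$$
For $k=\ell$ this is $n^{-\eps+o(1)}$. Requiring two more edges between the vertices of the path multiplies the bound by at most
$((k+1)^2p)^2$. Hence w.h.p.
\begin{itemize}
\item[(b)] there is no thin path of length $\ell$;
\item[(c)] no thin path of length less than $\ell$ has two additional edges between its vertices.
\end{itemize}
From now on we assume (a)--(c), the degree bound of Lemma~\ref{l: graph}, and the conclusion of Proposition~\ref{p: wegner} with
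$\varrho_0=d_*^{1-\eps}$.

\smallskip
\underline{Step 3}: {\it paths of large coordinates are thin.}
Let $(\lambda,\bv)$ be as in the statement, and let $z$ be the grid point nearest to $\lambda$. Then $|z|^2\ge\varrho_0$. Put
$$\tau=n^{-1/2+\eps},\qquad\tau'=2\kappa^{-1}\tau\log n,\qquad U=\{y:\ |v_y|>\tau'\}.$$
By \eqref{eq: vP} and Lemma~\ref{l: hits}, for each of our explorations, every $y$ with $|v_y|>\tau$ belongs to $\Lambda$.

Suppose that a path in $U$ of length at most $\ell$ has $s+1$ open vertices. By (a), one of their rays
$y_H\to\dots\to y_1\to y_0$ has the following property: for every $j\ge1$, each child $y\neq y_{j-1}$ of $y_j$ satisfies
$|v_y|\le\tau$. We have $y_0\in U$. By \eqref{eq: eig} and induction on $j$,
$$|v_{y_j}|\ge\frac{|v_{y_{j-1}}|-\tau\log n}{1-\kappa}\ge\frac{1-\kappa/2}{1-\kappa}\,|v_{y_{j-1}}|.$$
This gives $|v_{y_H}|>1$, which is impossible. So all such paths are thin, and by (b) every path in $U$ has length less than $\ell$.

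\smallskip
\underline{Step 4}: {\it solving the equation on $U$.}
Every strongly connected component of $U$ is a single vertex without a loop, or a cycle. Otherwise it contains a cycle together with
an {\it ear}, that is, a route that leaves the cycle by another edge and then returns to it. Follow the inner vertices of the ear and then go once around
the cycle. This is a path with two additional edges, contrary to (c). Consequently,
$$(\lambda-A_U)^{-1}_{xy}=\sum_{\pi}\lambda^{-|\pi|-1}\prod_{{\mathcal C}}\big(1-\lambda^{-|{\mathcal C}|}\big)^{-1},$$
where $\pi$ runs over the paths from $x$ to $y$ in $U$, and ${\mathcal C}$ over the cycles of $U$ that meet $\pi$.
For large $|\lambda|$ this is the Neumann series, and both sides are rational functions of $\lambda$.

By (a), at most $s$ edges other than its own go from a path in $U$ into $U$. Every cycle that meets the path contributes
such an edge, so the product has at most $s$ factors. Each factor has modulus at most $1/\kappa$.
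The same bound shows that the random walk which moves to a uniformly chosen child in $U$ follows any given path with probability at least
$2^{-s}$. So at most $2^s$ paths of a given length start at $x$.

Finally, \eqref{eq: eig} gives $(\lambda-A_U)\bv_U=g$, where $\bv_U$ is the restriction of $\bv$ to $U$ and
$\|g\|_\infty\le\tau'\log n$. Therefore
$$\|\bv\|_\infty\le\ell\,(2/\kappa)^s|\lambda|^{-\ell}\tau'\log n\le n^{-1/2+\eps+(1+\eps)\gamma+o(1)}.$$
As $\gamma\le1/2$, the result follows.
\end{proof}

\subsection{Pendant trees and the decay of the rearrangement}

A {\it pendant tree} is a set of vertices which receives no edge from outside and which spans a tree directed towards its root.
Such trees do not affect the non-zero eigenvalues, so the edges leaving them can be used to sample an eigenvector.

\begin{prop}\label{p: lower}
There is $C>0$ such that w.h.p., for every eigenvector with $\kappa\le|\lambda|\le1$ and every integer $h\ge0$,
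$$\big|\{y:\ |v_y|>4|\lambda|^h\|\bv\|_\infty\}\big|\le d_*^{-h}\log^Cn.$$
\end{prop}
\begin{proof}
We may assume that $d_*^{-h}\le n/\log^4n$. Split $[n]$ into at most $\log n$ blocks of size at most $2n/\log n$.
Fix $h$ and a block $J$. There are $O(\log^2n)$ such pairs, and all failure probabilities below will be $o(\log^{-2}n)$.

\smallskip
\underline{Step 1}: {\it finding trees without looking at the columns in $J$.}
Let $k_0=\lceil C_1\log n\rceil$. We run $\lfloor n/\log^3n\rfloor$ trials. At the start of a trial, let $Z$ consist of $J$ and of all
vertices whose columns have been revealed, and let $o$ be the first vertex outside $Z$. The trial {\it succeeds} if the vertices
from which $o$ can be reached form a pendant tree with root $o$ which avoids $Z$, has at most $k_0$ vertices, and has height at least $h$.
This can be decided by revealing at most $k_0$ columns outside $Z$. So $|Z|\le3n/\log n$ throughout.

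Consider an ordered tree with $k\le k_0$ vertices and offspring numbers $c_1,\dots,c_k$. Given the past, the trial finds
this tree outside $Z$ with probability at least
$$\prod_{i\le k}\binom{n-|Z|-k}{c_i}p^{c_i}(1-p)^{n-c_i}\ge c\prod_{i\le k}\frac{d^{c_i}e^{-d}}{c_i!}.$$
The last product is its probability under the Poisson$(d)$ Galton--Watson law. A Poisson$(d_*)$ tree has height at least $h$
with probability at least $cd_*^h$. It has more than $k_0$ vertices with probability at most $n^{-2}$ if $C_1$ is large
(see \cite[Chapter~I]{AN}). So each trial succeeds with conditional probability at least $cd_*^h$.
By Chernoff's inequality, except with probability $n^{-c}$, we find at least $cnd_*^h/\log^3n$ disjoint pendant trees.

\smallskip
\underline{Step 2}: {\it sampling one vector.}
Let $W$ be the union of these trees and $O$ the set of their roots. Both sets are determined by the columns outside $J$,
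and $W\cap J=\emptyset$. Condition on all entries of $A$ outside $O\times J$. The remaining entries are independent
Bernoulli$(p)$ variables, and $A_{W^c}$ is now fixed.

No edge enters $W$, and $A_W$ is nilpotent. So for $\lambda\ne0$, restriction to $W^c$ is an isomorphism between the
$\lambda$-eigenspaces of $A$ and $A_{W^c}$. Its inverse $\mathcal E$ extends a vector $u$ to $W$ by
$(\lambda-A_W)^{-1}A_{W,W^c}u$. For $|\lambda|\ge\kappa$ we always have $\|\mathcal E\|\le n^C$, because the trees have size at most $k_0$.

Fix $\lambda$ and an eigenvector $u$ of $A_{W^c}$. Put $j=\lceil d_*^{-h}K_0\log^5n\rceil$, with $K_0$ from Corollary~\ref{c: mult}.
If $j>|J|$ there is nothing to prove for this block. Otherwise let $t(u)$ be the $j$-th largest of the numbers $|u_y|$, $y\in J$.
If $x$ lies at depth $h$ in the tree with root $o$, then
$$(\mathcal Eu)_x=\lambda^{-h-1}\Big(\sum_{y\in J}A_{oy}u_y-\xi_o\Big),$$
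where $\xi_o$ is fixed by the conditioning. The expression in brackets has modulus at least $t(u)/2$ with probability at least $cj/n$.
Indeed, if $|\xi_o|\ge t(u)/2$, it suffices that the row of $o$ vanishes on $J$. Otherwise it suffices that this row has a single $1$ in $J$,
placed at one of the $j$ largest coordinates. These events are independent for different roots. Hence
\begin{equation}\label{eq: sample}
\|\mathcal Eu\|_\infty\ge|\lambda|^{-h}t(u)/2
\end{equation}
except with probability $\exp(-cK_0\log^2n)$.

\smallskip
\underline{Step 3}: {\it all eigenvectors.}
Consider the eigenspaces of $A_{W^c}$ with $\kappa\le|\lambda|\le1$ and dimension at most $K_0$. Take an $n^{-C_2}$-net in the unit
sphere of each of them. The nets have at most $\exp(CK_0\log n)$ points in total, so \eqref{eq: sample} holds for all these points
except with probability $\exp(-c\log^2n)$.

The map $u\mapsto t(u)$ is $1$-Lipschitz, and $\|\mathcal E\|$ and $|\lambda|^{-h}$ are at most $n^C$. So if $C_2$ is large, every unit
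vector $u$ in these eigenspaces satisfies
$$|\lambda|^{-h}t(u)/2\le\|\mathcal Eu\|_\infty+n^{-1}\le2\|\mathcal Eu\|_\infty.$$
By Corollary~\ref{c: mult}, w.h.p.\ no eigenspace has been omitted. Thus, for every eigenvector $\bv$, fewer than $j$ coordinates in $J$ exceed
$4|\lambda|^h\|\bv\|_\infty$. It remains to sum over the blocks.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Proposition~\ref{p: upper} with $\eps/2$ in place of $\eps$. This gives the upper bound in \eqref{eq: B1}
for $\gamma\le1/2-\eps/2$. For larger $\gamma$ that bound follows from $\|\bv\|_\infty\le1$.

Let $K'=\log^Cn$ be the factor in Proposition~\ref{p: lower}. For $j>K'$ take the largest $h$ with $K'd_*^{-h}<j$.
Since $|\lambda|=d_*^\gamma$, we get
$$v_j^*\le4|\lambda|^h\|\bv\|_\infty\le4\kappa^{-1}(K'/j)^\gamma\|\bv\|_\infty.$$
For $j\le K'$ the same final bound is trivial. As $\gamma$ is bounded away from $0$ and $\infty$, this proves \eqref{eq: B2} with a larger $C$.
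Summing the squares in \eqref{eq: B2} gives $1\le\|\bv\|_\infty^2\,n^{\max(1-2\gamma,0)}\log^{C'}n$, which is the lower bound in \eqref{eq: B1}.
\end{proof}

\section{The support of the limiting law. Proof of Theorem C}\label{s: support}

This section uses two further known results. The first is the theorem of Sah, Sahasrabudhe and Sawhney, in the form
given by their proof through Hermitization.

\begin{theor}[\cite{SSS}]\label{th: SSS}
The empirical spectral distribution of $A$ converges weakly in probability to a deterministic law $\Sigma_d$.
For almost every $z$,
$$\int\log|z-w|\,d\Sigma_d(w)=\int\log t\,d\sigma_z(t),$$
where $\sigma_z$ is the limiting distribution of the singular values of $A-z$.
\end{theor}

The second is the convergence of resolvent entries under local weak convergence, for {\it fixed} $\eta>0$ \cite{BL}.
The local limit of our graph is the tree in which every vertex has independent Poisson$(d)$ numbers of new outgoing and incoming edges.
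The Hermitization of $A-z$ on this tree is almost surely essentially self-adjoint \cite[Proposition~2.2]{B}.
So $(a_1,b_1,\Gamma_{11})$ converges in law to the corresponding entries for the tree, jointly for finitely many $z$.

On the tree, Lemma~\ref{l: det}(iii) holds with $\zeta=-z$ and becomes \eqref{eq: cav} with $\varrho=|z|^2$.
The phase of $z$ can be removed by a diagonal unitary conjugation, and $\mu=\nu$ by transposition. Thus
$$U_\eta(\varrho):=\int\log(t^2+\eta^2)\,d\sigma_z(t)$$
depends only on $\varrho$. The derivative of $\log\det(B^*B+\eta^2)$ with respect to $\log|z|^2$ is $-\operatorname{Re}(z\tr\Gamma)$.
By bounded convergence,
\begin{equation}\label{eq: Feta}
F_\eta(\varrho):=\frac{\partial U_\eta}{\partial\log\varrho}=\Exp\,\pi_0,\qquad \pi_0:=\frac{\varrho}{\varrho+XY}.
\end{equation}

We need the following convexity property of the Bethe entropy, due to Vontobel \cite{V}. We include its short proof.

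\begin{lemma}\label{l: bethe}
Let $g(u)=\log(u(1-u))$, and let $\pi,\pi'$ be probability vectors with $k\ge2$ coordinates, all positive. Then
$$\mathcal J(\pi,\pi'):=\sum_i(\pi_i-\pi_i')\big(g(\pi_i)-g(\pi_i')\big)\ge0.$$
If $k\ge3$, equality holds only for $\pi=\pi'$.
\end{lemma}
\begin{proof}
It suffices to show that the form $\sum_ig'(\pi_i)x_i^2$ is non-negative on $\{\sum_ix_i=0\}$, and positive definite when $k\ge3$.
Here $g'(u)=\frac{1-2u}{u(1-u)}$, so the claim is clear if all $\pi_i\le1/2$. Suppose $\pi_1>1/2$. The function $1/(ug'(u))$ is
strictly increasing on $(0,1/2)$. Hence
$$\sum_{i\ge2}\frac1{g'(\pi_i)}\le\frac1{g'(1-\pi_1)}=-\frac1{g'(\pi_1)},$$
with strict inequality when $k\ge3$. Now apply the Cauchy--Schwarz inequality to $x_1=-\sum_{i\ge2}x_i$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Fix $\eta>0$. Consider the solutions for two values $\varrho\ne\varrho'$ on the same tree. Primes refer to $\varrho'$, and $\Delta$
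denotes the difference between the two values of a quantity. The pairs $(\alpha_k,\alpha_k')$ and $(\beta_k,\beta_k')$ are independent and have
the same law, and \eqref{eq: mecke} holds for functions of these pairs. Define the probability vector
$$\pi=(\pi_0,\pi_*,\pi_1,\dots,\pi_D),\qquad\pi_*=\eta\hat\beta,\quad\pi_k=\alpha_k\hat\beta.$$
It is proportional to $(\varrho/Y,\eta,\alpha_1,\dots,\alpha_D)$. For $\eta>0$ all logarithms below have finite moments.

We have $g(\pi_0)=\log\varrho+\log\hat\alpha+\log\hat\beta$. Also
$$g\Big(\frac{\alpha\beta}{1+\alpha\beta}\Big)=\log\frac{\alpha}{1+\alpha\beta}+\log\frac{\beta}{1+\alpha\beta}.$$
By \eqref{eq: mecke} and the symmetry between $\alpha$ and $\beta$, these identities give
$$\Exp\sum_{k=0}^D\Delta\pi_k\,\Delta g(\pi_k)=\Delta F_\eta\,\Delta\log\varrho+2\,\Exp\Big[\sum_{k=0}^D\Delta\pi_k\,\Delta\log\hat\beta\Big].$$
The last term equals $-2\,\Exp[\Delta\pi_*\,\Delta\log\pi_*]$. The product $\Delta\pi_*\,\Delta\log\pi_*$ is non-negative and is at least
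$\Delta\pi_*\,\Delta g(\pi_*)$. Therefore
\begin{equation}\label{eq: mono}
\Delta F_\eta\,\Delta\log\varrho\ge\Exp\,\mathcal J(\pi,\pi')\ge0.
\end{equation}
In particular, $U_\eta$ is a convex function of $\log\varrho$.

By Theorem~\ref{th: SSS}, the logarithmic potential of $\Sigma_d$ is radial, so $\Sigma_d$ is rotation invariant. Moreover, as
$\eta\downarrow0$, for almost every $\varrho$,
$$U_\eta(\varrho)\to\int\log\max(\varrho,|w|^2)\,d\Sigma_d(w).$$
Suppose that $\Sigma_d$ vanishes on an open annulus contained in $\{0<|z|<\sqrt d\}$. The limit is then affine in $\log\varrho$ on the
corresponding interval, so by convexity $F_\eta$ converges to a constant there. Take $\varrho\ne\varrho'$ in this interval.
By \eqref{eq: mono}, $\Exp\,\mathcal J(\pi,\pi')\to0$.

Since $\mu=\nu$, we may take $s_a=s_b$ in Lemma~\ref{l: scales}. Part (i) of that lemma and Lemma~\ref{l: flow} give $c\le s_a\le C$.
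By \eqref{eq: tight}, the laws $\mu$ are tight as $\eta\downarrow0$. The same holds for $\varrho'$.
So along a subsequence the joint laws converge to a coupling of two non-trivial solutions with $\eta=0$.
In the limit, each of the events $\{\alpha>0\}$, $\{\alpha'>0\}$ and their union has a positive probability solving $x=1-e^{-dx}$.
Hence $\alpha>0$ if and only if $\alpha'>0$, almost surely, and likewise for $\beta$.

Realize the convergence almost surely, and consider the event that $D=2$ and that the limits of $\alpha_1,\alpha_2,Y$ are positive.
On this event $\pi_*,\pi_*'\to0$, so the corresponding term of $\mathcal J$ has non-negative lower limit.
By Fatou's lemma and the equality case of Lemma~\ref{l: bethe}, the limiting vectors
$$(\varrho/Y,\alpha_1,\alpha_2)\quad\mbox{and}\quad(\varrho'/Y',\alpha_1',\alpha_2')$$
are almost surely proportional on this event. Their three coordinate ratios are independent, so these ratios equal a constant $t>0$.
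Thus $\alpha'=t\alpha$, $X'=tX$ and $Y'=\varrho'Y/(t\varrho)$ almost surely. Substituting into \eqref{eq: cav}, we get
$\hat\alpha'=t(\varrho/\varrho')\hat\alpha$. But $(\hat\alpha,\hat\alpha')$ has the law of $(\alpha,\alpha')$, so $\hat\alpha'=t\hat\alpha$.
Hence $\varrho=\varrho'$, a contradiction.

So every annulus in the disc has positive mass. By rotation invariance the support of $\Sigma_d$ contains the disc,
and by Theorem~\ref{th: coste} it is contained in the disc.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADK} J.~Alt, R.~Ducatez, A.~Knowles, Delocalization transition for critical Erd\H os--R\'enyi graphs,
Comm. Math. Phys. 388 (2021), 507--579.

\bibitem{AT} J.~Alt, S.~Timhadjelt, Critical Erd\H os--R\'enyi digraph: all eigenvectors away from zero are delocalized,
arXiv:2606.24887.

\bibitem{AN} K.~B.~Athreya, P.~E.~Ney, {\it Branching Processes}, Springer, 1972.

\bibitem{B} C.~Bordenave, Spectrum of random graphs, in: {\it Advanced Topics in Random Matrices},
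Panor. Synth\`eses 53, Soc. Math. France, 2017.

\bibitem{BCC} C.~Bordenave, P.~Caputo, D.~Chafa\"\i, Spectrum of non-Hermitian heavy tailed random matrices,
Comm. Math. Phys. 307 (2011).

\bibitem{BCN} C.~Bordenave, S.~Coste, R.~R.~Nadakuditi, Detection thresholds in very sparse matrix completion,
Found. Comput. Math. 23 (2023).

\bibitem{BL} C.~Bordenave, M.~Lelarge, Resolvent of large random graphs, Random Structures Algorithms 37 (2010).

\bibitem{Coste} S.~Coste, Sparse matrices: convergence of the characteristic polynomial seen from infinity,
Electron. J. Probab. 28 (2023).

\bibitem{ESY} L.~Erd\H os, B.~Schlein, H.-T.~Yau, Local semicircle law and complete delocalization for Wigner random matrices,
Comm. Math. Phys. 287 (2009), 641--655.

\bibitem{He} Y.~He, Edge universality of sparse Erd\H os--R\'enyi digraphs, Ann. Probab. (2025).

\bibitem{HK} J.~Henheik, A.~Knowles, Bernoulli flow for Erd\H os--R\'enyi graphs, arXiv:2609.15566.

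\bibitem{LLTTY} A.~E.~Litvak, A.~Lytova, K.~Tikhomirov, N.~Tomczak-Jaegermann, P.~Youssef,
Structure of eigenvectors of random regular digraphs, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{LT} A.~Lytova, K.~Tikhomirov, On delocalization of eigenvectors of random non-Hermitian matrices,
Probab. Theory Related Fields 177 (2020).

\bibitem{MN} F.~L.~Metz, I.~Neri, Localization and universality of eigenvectors in directed random graphs,
Phys. Rev. Lett. 126 (2021).

\bibitem{MNR} F.~L.~Metz, I.~Neri, T.~Rogers, Spectral theory of sparse non-Hermitian random matrices,
J. Phys. A 52 (2019).

\bibitem{NV} H.~H.~Nguyen, V.~H.~Vu, Normal vector of a random hyperplane, Int. Math. Res. Not. (2018).

\bibitem{RP} T.~Rogers, I.~P\'erez Castillo, Cavity approach to the spectral density of non-Hermitian sparse matrices,
Phys. Rev. E 79 (2009).

\bibitem{RV} M.~Rudelson, R.~Vershynin, Delocalization of eigenvectors of random matrices with independent entries,
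Duke Math. J. 164 (2015).

\bibitem{SSS} A.~Sah, J.~Sahasrabudhe, M.~Sawhney, The limiting spectral law for sparse iid matrices, arXiv:2310.17635.

\bibitem{V} P.~O.~Vontobel, The Bethe permanent of a nonnegative matrix, IEEE Trans. Inform. Theory 59 (2013).

\end{thebibliography}

\end{document}
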